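# A superlinear improvement of the binary Gilbert–Varshamov bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** For binary codes of length $n$ and constant relative distance, the best known lower bound on the size exceeds the Gilbert–Varshamov bound by a factor of order $n$. Jiang and Vardy proved this in 2004, and it was recently extended to linear codes of every rate. We obtain a superlinear factor, using linear codes. For every relative distance in $(0,1/2)$ we gain $\Omega(n\log n)$ along an infinite sequence of lengths. For all large lengths we gain $n(\log n)^{1/2-o(1)}$. The codes are subcodes of random codes invariant under a group of even order. A key tool is a rigidity lemma for linear maps that nearly preserve a biased product measure.

## 1. Introduction

Let $A_2(n,d)$ be the largest size of a binary code of length $n$ and minimum distance at least $d$. Let $B_2(n,d)\le A_2(n,d)$ be the same quantity for linear codes. Put
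$$V=V(n,d)=\sum_{i<d}\binom ni .$$
The Gilbert–Varshamov (GV) bound [Gi, Va] says that $B_2(n,d)\ge 2^n/V$. How far it can be exceeded is a central question of coding theory. This question motivated the study of the weight distribution of random linear codes by Linial and Mosheiff [LM], continued by Samorodnitsky [Sam].

For constant $d/n\in(0,1/2)$, the following gains over $2^n/V$ were known.

| Authors | Codes | Gain |
|---|---|---|
| Jiang and Vardy [JV]; see also Vu and Wu [VW] | unrestricted | $\Omega(n)$ |
| Gaborit and Zémor [GZ] | linear, rate $1/2$, special lengths | $\Omega(n)$ |
| Hao, Huang, Livshyts and Tikhomirov [HHLT] | linear | $\Omega(\sqrt n)$ |
| Yuan and Zhu [YZ]; Saglam [Sag] | linear | $\Omega(n)$ |

To our knowledge, no gain of order larger than $n$ was known at any constant relative distance in $(0,1/2)$, even for nonlinear codes. We prove two such bounds.

**Theorem 1.** For every $\delta_0\in(0,1/2)$ there are $c>0$ and an infinite sequence of pairs $(n,d)$ with $d/n\to\delta_0$ such that
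$$B_2(n,d)\ \ge\ c\,n\log n\cdot\frac{2^n}{V(n,d)}.$$

**Theorem 2.** For every $\varepsilon>0$, all sufficiently large $n$, and all $d$ with $\varepsilon n\le d\le(1/2-\varepsilon)n$,
$$B_2(n,d)\ \ge\ \frac{n\sqrt{\log n}}{(\log\log n)^5}\cdot\frac{2^n}{V(n,d)}.$$

Both theorems also improve the best known lower bound on $A_2(n,d)$. They do not change the exponential rate of the GV bound. For Euclidean sphere packings, the analogous linear factor was first surpassed by Venkatesh [Ve], and then by Campos, Jenssen, Michelen and Sahasrabudhe [CJMS] and by Klartag [Kl].

### The idea

Call a nonzero codeword *bad* if its weight is less than $d$. There are two known ways to gain a factor $n$ for linear codes.

- Impose a symmetry group $G$ of order about $n$, so that bad words come in large orbits [GZ].
- Show that the bad words are linearly independent, and remove them all with one parity check [YZ].

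To combine these, the extra parity check should be $G$-invariant. If the code has a $D$-dimensional space of invariant linear functionals, one can hope to gain $|G|D$.

Suppose $G$ has $\ell$ regular orbits on the coordinates, so that $n=\ell|G|$. If $|G|$ is odd, Maschke's theorem gives $D\le\ell$, and the gain is still at most $n$. If $|G|$ is even, $D$ can be much larger. For example, translating a quadratic polynomial on $\mathbb F_2^s$ does not change its quadratic part. We use this to get $\ell=O(1)$ and $D=\Theta(\log n)$.

The main difficulty is to control degenerate bad words, and degenerate tuples of them, in a random $G$-invariant code. Section 2 supplies the tool for this.

### Conventions

Logarithms are binary, $h$ is the binary entropy function, and $|x|$ is Hamming weight. We write $\mathrm{Ent}$ for Shannon entropy and $\mathrm{KL}$ for relative entropy. An *information set* of a linear code is a set of coordinates onto which the code projects bijectively.

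We fix $\varepsilon\in(0,1/4)$. Implied constants may depend on $\varepsilon$. We assume $\delta=d/n\in[\varepsilon,1/2-\varepsilon]$ and put
$$\theta=\frac{\delta}{1-\delta},\qquad \rho=\frac{1-\theta}{1+\theta}=1-2\delta,\qquad L=\log n.$$
Then $\theta^{-d}(1+\theta)^n=2^{nh(\delta)}=\Theta(\sqrt n\,V)$, by Stirling's formula.

## 2. A rigidity lemma

**Lemma 3.** For every $\xi>0$ there is $\kappa=\kappa(\xi,\varepsilon)>0$ with the following property. Let $\alpha\in[\varepsilon/2,1/2-\varepsilon/2]$ and $T\in GL_j(\mathbb F_2)$. Let $w$ be a random vector in $\mathbb F_2^j$, and put $v=Tw$. Suppose that
$$\Pr(w_i=1)\le\alpha\ \text{ and }\ \Pr(v_i=1)\le\alpha\ \text{ for all } i,\qquad \mathrm{Ent}(w)\ge(h(\alpha)-\kappa)j.$$
Then for all but at most $\xi j$ indices $i$ there is an index $i'$ with $\Pr(v_i\ne w_{i'})\le\xi$.

The last step of the proof is modelled on linearity and dictatorship tests [BLR, PRS].

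*Proof.* In this proof $o(1)$ tends to zero as $\kappa\to0$, uniformly in $j,\alpha,T,w$, and $o(j)$ means $o(1)j$. We identify vectors with subsets of $[j]$. Let $\nu_p$ be the product of $j$ Bernoulli($p$) measures.

We use Marton's inequality [Ma]: any random vector $Z$ can be coupled with a sample of $\nu_p$ at expected Hamming distance at most $\sqrt{j\,\mathrm{KL}(Z\|\nu_p)/2}$.

For subspaces $E,E'$, let
$$\operatorname{dist}(E,E')=\dim(E+E')-\dim(E\cap E').$$
This is the graph metric in which two subspaces are adjacent if one is a hyperplane of the other. Adding a fixed subspace, or intersecting with one, does not increase it. For $X,Y\subseteq[j]$ define
$$\Delta(X,Y)=\operatorname{dist}(T\mathbb F_2^X,\mathbb F_2^Y),$$
where $\mathbb F_2^X$ is the space of vectors supported on $X$. For $*\in\{\cup,\cap\}$ we have
$$\Delta(X*X',Y*Y')\le\Delta(X,Y)+\Delta(X',Y'). \tag{1}$$
Also,
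$$\big||X|-|Y|\big|\le\Delta(X,Y),\qquad |Y+Y'|\le\Delta(X,Y)+\Delta(X,Y'). \tag{2}$$

**Step 1: $T$ maps many coordinate subspaces close to coordinate subspaces.**

Let $w'$ be an independent copy of $w$, and put $Z=w+w'$ and $Z'=TZ$. We show that
$$\mathbb E\,\Delta(Z,Z')=o(j). \tag{3}$$

The hypotheses give $\mathrm{KL}(w\|\nu_\alpha)\le h(\alpha)j-\mathrm{Ent}(w)\le\kappa j$, and the same holds for $v$. Put
$$\gamma=2\alpha(1-\alpha),\qquad q_0=\frac{\alpha^2}{\alpha^2+(1-\alpha)^2},\qquad q_1=\frac12.$$
If $w$ had law $\nu_\alpha$, then $Z$ would have law $\nu_\gamma$, and given $Z=z$ the bits $w_i$ would be independent with means $q_{z_i}$. So the chain rule gives
$$\mathrm{KL}(Z\|\nu_\gamma)+\mathbb E_{z\sim Z}\,\mathrm{KL}\Big((w\mid Z=z)\ \Big\|\ \bigotimes_i\mathrm{Ber}(q_{z_i})\Big)\le2\kappa j.$$

By Marton's inequality, $\mathbb E|Z|=\gamma j+o(j)$. Relative entropy with respect to a product measure is at least the sum of the marginal relative entropies. Hence Pinsker's inequality and the uniform continuity of $h$ give
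$$\mathbb E_{z\sim Z}\sum_i\big|\mathrm{Ent}(w_i\mid Z=z)-h(q_{z_i})\big|=o(j).$$
The same statements hold for $(v,Z')$. Conditioning on $Z'$ is the same as conditioning on $Z$.

Given $z$, let $z'=Tz$. Let $r(z)$ be the rank of the submatrix of $T$ with rows outside $z'$ and columns in $z$. There is a basis of the linear functionals of $w$ consisting of

- all the $w_i$ with $i\notin z$,
- $r(z)$ of the $v_i$ with $i\notin z'$, and
- $|z|-r(z)$ of the $w_i$ with $i\in z$.

Apply subadditivity of entropy in this basis and average over $z$. This gives
$$\mathrm{Ent}(w\mid Z)\le\big((1-\gamma)h(q_0)+\gamma\big)j-(1-h(q_0))\,\mathbb E\,r(Z)+o(j).$$
On the other hand, $\Pr(Z_i=1)\le\gamma<1/2$, so
$$\mathrm{Ent}(w\mid Z)=2\,\mathrm{Ent}(w)-\mathrm{Ent}(Z)\ge(2h(\alpha)-h(\gamma)-2\kappa)j.$$
We have $2h(\alpha)-h(\gamma)=(1-\gamma)h(q_0)+\gamma$, and $h(q_0)$ is bounded away from $1$. Therefore $\mathbb E\,r(Z)=o(j)$. Since $\Delta(z,z')=|z'|-|z|+2r(z)$, this proves (3).

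**Step 2: extension to all coordinate subspaces.**

Let $\omega(X)=\min_Y\Delta(X,Y)$, and let $F(X)$ be a minimizer. The function $\omega$ is $1$-Lipschitz. By (1) it is subadditive under unions and intersections. By (3) and Marton's inequality, $\mathbb E_{\nu_\gamma}\omega=o(j)$.

A union of $b$ intersections, each of $a$ independent samples of $\nu_\gamma$, has law $\nu_p$ with $p=1-(1-\gamma^a)^b$. For each $a$, some $b\le\lceil\gamma^{-a}\rceil$ gives $|p-1/2|\le2^{-a}$. Thus
$$\mathbb E_{\nu_{1/2}}\omega\le a\lceil\gamma^{-a}\rceil\,o(j)+2^{-a}j.$$
Letting $a$ grow slowly as $\kappa\to0$, we get $\mathbb E\,\omega(U)=o(j)$ for a uniformly random set $U$.

By (1), both $|F(U)\cap F(U^c)|$ and $j-|F(U)\cup F(U^c)|$ are at most $\omega(U)+\omega(U^c)$. So $F(U^c)$ and $F(U)^c$ differ in $o(j)$ elements on average, and $\mathbb E\,\Delta(U^c,F(U)^c)=o(j)$.

Now fix any $X$. The set $U'=U+X$ is also uniform, and $X=(U\cap U'^c)\cup(U^c\cap U')$. By (1), uniformly in $X$,
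$$\mathbb E_U\,\Delta\big(X,\ F(U)+F(U+X)\big)=o(j). \tag{4}$$

**Step 3: finding the matching coordinates.**

Let $f_i(U)=(-1)^{F(U)_i}$. Let $M$ be a random $j\times j$ matrix whose $i$-th row equals $S$ with probability $\widehat f_i(S)^2$. Then
$$\mathbb E_M(-1)^{(MX)_i}=\mathbb E_U\,f_i(U)f_i(U+X).$$
Thus each coordinate of $MX$ has the same law as that coordinate of $F(U)+F(U+X)$. By (2) and (4), uniformly in $X$ and $Y$,
$$\mathbb E_M|MX|=|X|+o(j),\qquad \mathbb E_M|MX+Y|\le\Delta(X,Y)+o(j). \tag{5}$$

Average the first estimate over $X\sim\nu_{1/2}$. This shows that $M$ has $o(j)$ zero rows in expectation. Next average it over $X\sim\nu_{1/4}$. A row of weight one contributes $1/4$, and a heavier row contributes at least $3/8$. So in expectation only $o(j)$ rows have weight different from one.

The second estimate in (5), together with (3), gives $\mathbb E|MZ+Z'|=o(j)$ when $M$ is independent of $Z$. Fix an $M$ for which both of these $o(j)$ bounds hold. For all but $o(j)$ indices $i$, there is then an $i'$ with $\Pr(Z'_i\ne Z_{i'})=o(1)$. This probability equals $2p(1-p)$, where
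$$p=\Pr(v_i\ne w_{i'})\le2\alpha\le1-\varepsilon.$$
Hence $p=o(1)$. ∎

## 3. Counting lemmas

Let a finite group act on a set $\Omega$, and let $J\subseteq\mathbb F_2^\Omega$ be an invariant linear code of dimension $j$. Given a tuple in $J^\ell$, form a random word $u$ by applying a uniform group element to a uniformly chosen entry of the tuple. Call the tuple

- *$\alpha$-sparse* if $\Pr(u_x=1)\le\alpha$ for all $x\in\Omega$;
- *separated* if $\Pr(u_x\ne u_y)\ge\varepsilon/4$ for all distinct $x,y\in\Omega$.

Part (a) of the next lemma is the standard entropy bound for balanced codes, used for random quasi-group codes by Bazzi and Mitter [BM]. Part (b) is the strict improvement that we need.

**Lemma 4.**

(a) For $\alpha\le1/2$, at most $2^{h(\alpha)\ell j}$ tuples are $\alpha$-sparse.

(b) For every $\sigma>0$ there is $\kappa=\kappa(\sigma,\varepsilon)>0$ such that the following holds. Suppose $\alpha\in[\varepsilon/2,1/2-\varepsilon/2]$ and $J$ has information sets $I,I'$ with $|I'\setminus I|\ge\sigma j$. Then at most $2^{(h(\alpha)-\kappa)\ell j}$ tuples are both $\alpha$-sparse and separated.

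*Proof.* Choose a uniform tuple from the family being counted, and then form $u$. By subadditivity and concavity of entropy, the family has size at most $2^{\ell\,\mathrm{Ent}(u)}$. The defining inequalities survive averaging over the tuple.

For any information set $I$ we have $\mathrm{Ent}(u)=\mathrm{Ent}(u_I)\le h(\alpha)j$. This proves (a).

For (b), take $\kappa$ from Lemma 3 with $\xi<\min(\sigma,\varepsilon/4)$. If $\mathrm{Ent}(u)>(h(\alpha)-\kappa)j$, apply that lemma to $w=u_I$ and $v=u_{I'}$. It gives $x\in I'\setminus I$ and $y\in I$ with $\Pr(u_x\ne u_y)<\varepsilon/4$, a contradiction. ∎

For a linear code $E\subseteq\mathbb F_2^\Omega$ and any $a\in\mathbb F_2^\Omega$, Poisson summation gives
$$\sum_{x\in E+a}\theta^{|x|}\ \le\ \sum_{x\in E}\theta^{|x|}\ =\ |E|\Big(\frac{1+\theta}2\Big)^{|\Omega|}\sum_{y\in E^\perp}\rho^{|y|}. \tag{6}$$
The inequality in (6) holds with any number in $(0,1)$ in place of $\theta$.

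**Lemma 5.** Let $E$ be a linear code of dimension at most $t$, where $t>0$. Suppose $E$ is invariant under a permutation group whose orbits all have size at least $m$. Then for $0<z<1$,
$$\sum_{y\in E}z^{|y|}\le\exp\big(t\,z^{m/t}\big).$$

*Proof.* Let $I$ be a uniformly random translate of an information set. Each coordinate lies in $I$ with probability at most $t/m$, so $|y|\ge(m/t)\,\mathbb E|y_I|$. By Jensen's inequality the sum is at most
$$\mathbb E\sum_{y\in E}z^{(m/t)|y_I|}\le(1+z^{m/t})^t.\qquad∎$$

**Lemma 6.** There is $c_0=c_0(\varepsilon)>0$ such that every coset of a linear code $E\subseteq\mathbb F_2^n$ contains at most
$$O\big(V|E|2^{-n}\big)\sum_{y\in E^\perp}e^{-c_0|y|}$$
words of weight less than $d$.

*Proof.* By Poisson summation, the count is at most $|E|2^{-n}\sum_{y\in E^\perp}\sum_{i<d}|K_i(|y|)|$. Here the Krawtchouk polynomial $K_i(b)$ is the coefficient of $z^i$ in $(1-z)^b(1+z)^{n-b}$.

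Let $|z|=\theta$ and $\tau=\arg z\in[-\pi/2,\pi/2]$. For small enough $c_0$,
$$|1+z|\le(1+\theta)e^{-c_0\tau^2},\qquad |1-z|\le\sqrt{1+\theta^2}\le(1+\theta)e^{-c_0-c_0\tau^2}.$$
On the other half of the circle the two factors exchange roles. Cauchy's formula gives
$$|K_i(b)|\le O\big(\theta^{-i}(1+\theta)^nn^{-1/2}\big)\big(e^{-c_0b}+e^{-c_0(n-b)}\big).$$
The first factor sums to $O(V)$ over $i<d$. Finally, $\sum_{y\in E^\perp}e^{-c_0(n-|y|)}$ is a weight sum over the coset $E^\perp+\mathbf 1$. By (6) it is at most $\sum_{y\in E^\perp}e^{-c_0|y|}$. ∎

The next lemma counts circuits, meaning minimal linearly dependent sets, by Fourier moments as in [Sam]. It then removes an independent set with one parity check, as in [YZ].

**Lemma 7.** Let $D$ be sufficiently large and $2^{-D/2}\le\beta\le2^{-D/4}$. Let $\mathcal B\subseteq\mathbb F_2^D\setminus\{0\}$ have size at most $4\beta2^D$. Suppose that, for $k=3$ and $k=4$, at most $4\beta^k2^{(k-1)D}$ ordered $k$-tuples of distinct elements of $\mathcal B$ sum to zero. Then some subspace of size at least $D/(160\beta)$ is disjoint from $\mathcal B$.

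*Proof.* Put $S=4\beta2^D$. Allowing repetitions, the number of ordered zero-sum $k$-tuples in $\mathcal B$ is
$$Z_k=2^{-D}\sum_{y}\Big(\sum_{x\in\mathcal B}(-1)^{x\cdot y}\Big)^k.$$
Since $\beta^22^D\ge1$, we have $Z_4\le4\beta^42^{3D}+3S^2\le S^42^{-D}$. Hence $Z_k\le S^{k-4}Z_4\le S^k2^{-D}$ for $k\ge4$. Together with the hypothesis for $k=3$, this shows that $\mathcal B$ contains at most $S^k2^{-D}/k!$ circuits of each size $k\ge3$. It contains no smaller circuits.

Choose $p=2^{-q}$ with $D/20<pS\le D/10$. Let $U$ be the kernel of a uniformly random linear map $\mathbb F_2^D\to\mathbb F_2^q$. Then $|U|\ge p2^D>D/(80\beta)$.

A circuit of size $k$ lies in $U$ with probability $p^{k-1}$. So the expected number of circuits in $\mathcal B\cap U$ is at most
$$\frac{e^{pS}}{p2^D}\le\frac{80\,e^{D/10}}{D\,2^{D/4}}<1.$$
Fix $U$ such that $\mathcal B\cap U$ is linearly independent. Some linear functional on $U$ equals $1$ on all of $\mathcal B\cap U$. Its kernel is the required subspace. ∎

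## 4. The construction

We state one criterion that yields both theorems. The extra coordinates described by $\mathcal O$ and $f$ below serve only to reach every length. For Theorem 1 we take $\mathcal O=\varnothing$ and $f=0$.

**The group algebra.** Let $G=A\rtimes P$, where $A$ is cyclic of odd order and $P$ is a $2$-group. Put $N=|G|$ and $R=\mathbb F_2[G]$. For a subgroup $H$, a superscript $H$ denotes the elements fixed by left multiplication by $H$. Thus $R^A$ is a two-sided ideal of dimension $|P|$.

Fix a decomposition into two-sided ideals
$$R=R_0\oplus R_*,\qquad R_*=\bigoplus_{i\in\mathcal I}R_i,\qquad R^A\subseteq R_0.$$
Put $t_0=\dim R_0$. Dimensions are over $\mathbb F_2$ unless stated otherwise.

**The coordinates.** Let $\mathcal O$ be a list of quotients of $G$ by subgroups of $A$. Assume that $|O|/|P|$ is a power of $3$ for each $O\in\mathcal O$, and that no size occurs more than twice. Let $\pi_O:R\to\mathbb F_2[O]$ be the quotient homomorphism. Identify
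$$\mathbb F_2^n=R^\ell\ \oplus\ \bigoplus_{O\in\mathcal O}\mathbb F_2[O]\ \oplus\ \mathbb F_2^f.$$
The group $G$ permutes the coordinates by left multiplication, fixing the last $f$. We call the first $\ell N$ coordinates the *main* coordinates.

**The labels.** Fix a $G$-invariant subspace $W\subseteq(R^A)^\ell$. Fix a surjective linear map
$$(\lambda,\varphi):W\to\mathbb F_2^D\oplus\mathbb F_2^f$$
that is constant on $G$-orbits.

**The random code.** Fix positive integers $b_i$ for $i\in\mathcal I$. Choose matrices $M_i\in R_i^{\ell\times b_i}$ and column vectors $\psi_O\in R_*^\ell$ uniformly and independently. Viewing $x$ as a row vector, define
$$\mathcal C=\Big\{\big(x+w,\ (\pi_O(x\psi_O))_{O\in\mathcal O},\ \varphi(w)\big)\ :\ w\in W,\ x\in R_*^\ell,\ xM_i=0\text{ for all }i\Big\}.$$
This is a $G$-invariant linear code. A codeword determines its pair $(x,w)$. Its *label* is $\lambda(w)$. The label is a linear function of the codeword and is constant on $G$-orbits.

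Put
$$r=\sum_i b_i\dim R_i,\qquad k_0=\ell(N-t_0)-r+\dim W-D,\qquad \mu=2^{k_0}V/2^n.$$
Every label is carried by at least $2^{k_0}$ codewords.

**Proposition 8.** There are $\eta,c>0$, depending only on $\varepsilon$, with the following property. Suppose the data above are given for a sequence of lengths $n\to\infty$ and satisfy these conditions.

- **(H1) Sizes.** We have $\ell\ge1/\eta$, $\ell N=(1-o(1))n$, $|A|=n^{1-o(1)}$ and $f=o(L)$. The group $G$ has at most $n^{1/20}$ subgroups of $2$-power order.
- **(H2) Few submodules.** For $k\le4$ and $t\ge1$, every right submodule of $R_*^k$ has at most $2^{\eta\ell t}$ submodules of dimension $t$, and at most that many of codimension $t$. Every nonzero right $R_*$-module has dimension at least $t_{\min}$, where $t_{\min}/|P|\to\infty$ and $\ell t_{\min}/L\to\infty$.
- **(H3) $R_0$ is small.** We have $N/t_0\ge L^2$. If $\mathcal O\neq\varnothing$, then $t_0=o(L)$ and $\min_O|O|/(t_0\log L)\to\infty$.
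- **(H4) Rates.** We have $|b_i/\ell-h(\delta)|\le5\eta$ for all $i$. If a nonidentity element of $A$ fixes a nonzero element of $R_i$, then $b_i/\ell\ge h(\delta)+3\eta$.
- **(H5) Labels.** Nonzero words of $W$ have weight at least $d$. Also $\dim W\le L/20$ and $D\to\infty$.
- **(H6) Density.** We have $2^{-D/2}\le\mu/N\le2^{-D/3}$.

Then $B_2(n,d)\ge c\,ND\cdot2^n/V$ for all large $n$ in the sequence.

## 5. Proof of Proposition 8

Write $h=h(\delta)$ and $\alpha=d/(\ell N)=\delta+o(1)$. We choose constants in the following order, uniformly for $\delta\in[\varepsilon,1/2-\varepsilon]$.

1. Choose $\zeta\in(0,1/2)$ with $3\rho^{1/(2\zeta)}\le(1-h)/2$.
2. Let $\kappa$ be given by Lemma 4(b) with $\sigma=\zeta/20$.
3. Choose $\eta$ sufficiently small. In particular, require $8\eta\le\min\{\kappa,\ h-h(\delta/2),\ 1-h\}$.

Consider $k\le4$ pairs $(x_a,w_a)\in R_*^\ell\times W$. Let $X$ and $\mathbf w$ be the $k\times\ell$ matrices with rows $x_a$ and $w_a$. The *module* of the tuple is the right submodule $J\subseteq R_*^k$ generated by the columns of $X$. It splits as $J=\bigoplus_iJ_i$ with $J_i\subseteq R_i^k$.

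The columns of $XM_i$ are independent and uniform in $J_i$. So all $k$ pairs give codewords with probability
$$p(J)=\prod_i|J_i|^{-b_i}. \tag{7}$$
Independently of this event, the vectors $X\psi_O$ are independent and uniform in $J$.

By (H5), every bad word has $x\ne0$, so its module is nonzero. We will repeatedly use the following consequence of (H1) and (H2):
$$\sum_{t\ge t_{\min}}2^{-\eta\ell t}=n^{-\omega(1)}. \tag{8}$$

### 5.1 Very light words and odd-order stabilizers

**Claim A.** With probability $1-o(1)$, the code $\mathcal C$ has minimum distance at least $d/2$, and no bad word is fixed by a nonidentity element of $A$.

*Proof.* Take $k=1$ and a nonzero module $J$ of dimension $j$. The entries of $x+w$ lie in the right ideal $J\oplus R^A$. Its dimension is $j+|P|=(1+o(1))j$. We apply Lemma 4(a) to this ideal, with $G$ acting by right translation.

At most $2^{(h(\delta/2)+o(1))\ell j}$ pairs with module $J$ satisfy $|x+w|<d/2$. By (H4), $p(J)\le2^{-(h-5\eta)\ell j}$.

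Similarly, at most $2^{(h+o(1))\ell j}$ pairs with module $J$ satisfy $|x+w|<d$. If a nonidentity element of $A$ fixes $x$, then it fixes the component of $x$ in each $R_i^\ell$. In that case (H4) gives $p(J)\le2^{-(h+3\eta)\ell j}$.

There are at most $2^{\eta\ell j}$ modules of dimension $j$. In both cases the expected number of offending words is therefore bounded by the sum (8). ∎

### 5.2 Bad words are generic

**Claim B.** With probability $1-o(1)$, the following event $\mathcal E$ holds. Every bad word has trivial stabilizer in $G$, and any $k\le4$ bad words from distinct $G$-orbits have module $R_*^k$.

*Proof.* Let $H$ be a $2$-subgroup of $G$. We allow either $k=1$ with any such $H$, or $2\le k\le4$ with $H=1$. Call a tuple $(c_1,\dots,c_k)$ of bad words *$H$-admissible* if:

- each $c_a$ is fixed by $H$;
- $gc_a$ and $g'c_{a'}$ differ in at least $\varepsilon\ell N/4$ main coordinates, unless $a=a'$ and $gH=g'H$;
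- when $k\ge2$, each single word $c_a$ has module $R_*$.

Let $Y(J)$ be the expected number of $H$-admissible $k$-tuples with module $J$.

Put $m=N/|H|$ and $\Omega=[k]\times(H\backslash G)$. Identify $(R^H)^k$ with $\mathbb F_2^\Omega$, which divides weights by $|H|$. The group $G$ acts on $\Omega$ on the right, with $k$ orbits of size $m$.

For an admissible tuple, the $\ell$ columns of $X+\mathbf w$ lie in $\mathbb F_2^\Omega$. They form an $\alpha$-sparse tuple because each word is bad. They also form a separated tuple. Indeed, the disagreement probability at $(a,Hy)$ and $(a',Hy')$ is the fraction of main coordinates where $y^{-1}c_a$ and $y'^{-1}c_{a'}$ differ.

Each of $R_0$ and the $R_i$ is a direct summand of the free left $\mathbb F_2[H]$-module $R$. The ring $\mathbb F_2[H]$ is local, so these summands are free. Passing to $H$-fixed elements therefore divides their dimensions by $|H|$. Thus $E_H=(R_*^H)^k$ has codimension $kt_0/|H|$ in $\mathbb F_2^\Omega$, and
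$$p(E_H)=2^{-kr/|H|}.$$

The module $J$ of an admissible tuple is a nonzero submodule of $E_H$. Let $j$ be its dimension and $t$ its codimension in $E_H$.

**Case 1: $t>\zeta m$.** The columns of $X+\mathbf w$ lie in the right-invariant code
$$\tilde J=J\oplus(R^A\cap R^H)^k.$$
Its dimension is $\tilde j\le j+4|P|=(1+o(1))j$, and its codimension in $\mathbb F_2^\Omega$ is at least $t$. Let $I$ be an information set of $\tilde J$. We find a second information set $I'$ far from $I$.

If $k=1$, the action is transitive and $|I|\le(1-\zeta)m$. By averaging, some translate $I'$ of $I$ has $|I'\setminus I|\ge\zeta\tilde j$.

If $k\ge2$, then $I$ misses at least $\zeta N/4$ points of some orbit. By admissibility, the projection of $\tilde J$ to that orbit has dimension at least $N-t_0$. Choose an information set $I'$ containing $N-t_0$ points of that orbit. Then
$$|I'\setminus I|\ge\zeta N/4-t_0\ge\zeta\tilde j/20.$$

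In either case, Lemma 4(b), (7) and (H4) give
$$Y(J)\le2^{(h(\alpha)-\kappa)\ell\tilde j}\,2^{-(h-5\eta)\ell j}\le2^{-2\eta\ell j}. \tag{9}$$

**Case 2: $t\le\zeta m$.** Let $t'=t+kt_0/|H|$ be the codimension of $J$ in $\mathbb F_2^\Omega$. By (H3), $t'\le2\zeta m$.

Fix an $H$-fixed $\mathbf w\in W^k$. Let $\mathrm{wt}$ be the total weight of the $k$ words outside their last $f$ coordinates. Since $\theta<1$, the indicator that all the words are bad is at most
$$\theta^{(\mathrm{wt}-kd)/|H|}.$$
We sum this over all $X$ with columns in $J$, and average over the $\psi_O$. The result factors over the columns and the members of $\mathcal O$.

*Main coordinates.* Each column of $X+\mathbf w$ ranges over a coset of $J$. By (6) and Lemma 5, the $\ell$ columns together contribute at most
$$|J|^\ell\Big(\frac{1+\theta}2\Big)^{k\ell m}\exp\big(\ell t'\rho^{m/t'}\big).$$
If $t\ge t'/2$, the last factor is at most $\exp(2\ell t\rho^{1/(2\zeta)})\le2^{(1-h)\ell t/2}$. Otherwise $t'\le8t_0/|H|$, so $m/t'\ge L^2/8$ and the last factor is $1+o(1)$.

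*Coordinates in $\mathcal O$.* Put $m_O=|O|/|H|$. The group $H$ embeds in $O$, so $\pi_O$ maps $R^H$ onto $\mathbb F_2[O]^H$. Hence $\pi_O(J)$ is a right-invariant code of length $km_O$ and codimension at most $t'$, with coordinate orbits of size $m_O$. The vector $\pi_O(X\psi_O)$ is uniform in this code. By (6) and Lemma 5, its contribution is at most
$$\Big(\frac{1+\theta}2\Big)^{km_O}\min\Big\{2^{km_O},\ \exp\big(t'\rho^{m_O/t'}\big)\Big\}.$$
Use the first bound when $m_O\le t'$, and the second otherwise. The sizes grow geometrically and each occurs at most twice, so the product of the minima is $2^{O(t')}$. By (H3) this is at most $2^{O(t)}n^{o(1)}$ when $\mathcal O\ne\varnothing$. When $\mathcal O=\varnothing$, the product is $1$.

*Combining the factors.* By (7) and (H4),
$$|J|^\ell p(J)\le2^{(\ell(N-t_0)-r)k/|H|}\;2^{-(1-h-5\eta)\ell t}.$$
Since $f=o(L)$, $\dim W\ge D$ and $\mu\le N\le n$, we also have
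$$2^{\ell(N-t_0)-r}\,\theta^{-d}\Big(\frac{1+\theta}2\Big)^{n-f}\le n^{1/2+o(1)}\mu\le n^{3/2+o(1)}.$$
The factors depending on $t$ multiply to at most $2^{-((1-h)/2-5\eta-O(1/\ell))\ell t}$. This is at most $2^{-2\eta\ell t}$ for small $\eta$, because $\ell\ge1/\eta$. Summing over $\mathbf w$ gives
$$Y(J)\le|W|^k\,n^{3k/(2|H|)+o(1)}\,2^{-2\eta\ell t}. \tag{10}$$

**Summing over modules.** Use (H2) to count modules by dimension in Case 1 and by codimension in Case 2. Then (8), (9) and (10) give
$$\sum_{0\ne J\subsetneq E_H}Y(J)=n^{-\omega(1)}. \tag{11}$$
For $k=1$ and $H\ne1$, (10) and (H5) give $Y(E_H)\le n^{1/20+3/4+o(1)}$. By (H1), the expected number of words that are $H$-admissible for some $H\neq1$ is therefore at most
$$n^{17/20+o(1)}. \tag{12}$$

Now assume the conclusion of Claim A. Distinct codewords differ in at least $d/2-o(n)\ge\varepsilon\ell N/4$ main coordinates. The stabilizer $H$ of a bad word meets $A$ trivially. Hence $H$ is a $2$-group, and the word is $H$-admissible.

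If one bad word has a nontrivial stabilizer, then so do all its $|A|$ distinct $A$-translates. Since $|A|=n^{1-o(1)}$, (12) and Markov's inequality show that this has probability $o(1)$.

Next apply (11) with $H=1$ and $k=1$. With probability $1-o(1)$, every bad word has module $R_*$. On these events, any $k\le4$ bad words from distinct orbits form an admissible tuple with $H=1$. Applying (11) for $k=2,3,4$ completes the proof. ∎

### 5.3 The labels of bad words

**Claim C.** There is $C=C(\varepsilon)\ge1$ such that the following holds for $k\le4$ and any labels $a_1,\dots,a_k$. The expected number of $k$-tuples of bad words with these labels and with module $R_*^k$ is at most $(C\mu)^k$.

*Proof.* Put $Q=\bigoplus_O\pi_O(R_*)$. For each label $a$, define
$$F_a=\{(x+w,\ q,\ \varphi(w)):\ x\in R_*^\ell,\ q\in Q,\ w\in W,\ \lambda(w)=a\}.$$
These sets are cosets of the linear code $F_0$, and $|F_0|=2^{k_0+r}|Q|$.

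For a tuple with module $R_*^k$, the parity checks hold with probability $2^{-kr}$. The $\mathcal O$-parts of the $k$ words are independent and uniform in $Q$. So the expectation in the claim is at most
$$\prod_{i=1}^k\frac{\#\{v\in F_{a_i}:|v|<d\}}{2^r|Q|}.$$
By Lemma 6, each factor is at most $O(\mu)\sum_{y\in F_0^\perp}e^{-c_0|y|}$.

Let $y\in F_0^\perp$. Its restriction to each of the $\ell$ main blocks lies in $R_*^\perp$, and its restriction to $O$ lies in $\pi_O(R_*)^\perp$. These are transitive codes of dimension at most $t_0$. The restrictions determine $y$, because $\varphi(\ker\lambda)=\mathbb F_2^f$. Lemma 5 and (H3) now give
$$\sum_{y\in F_0^\perp}e^{-c_0|y|}\le\exp\Big(\ell t_0e^{-c_0N/t_0}+t_0\sum_Oe^{-c_0|O|/t_0}\Big)=1+o(1).\qquad∎$$

We can now finish the proof of Proposition 8. Let $\mathcal B\subseteq\mathbb F_2^D$ be the set of labels of bad words, and put $\beta=C\mu/N$. By (H6), $2^{-D/2}\le\beta\le2^{-D/4}$ for large $n$.

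Suppose $\mathcal E$ holds and $a_1,\dots,a_k\in\mathcal B$ are distinct, where $k\le4$. Bad words with these labels lie in distinct orbits, each of size $N$. Translating them independently gives $N^k$ tuples of the kind counted in Claim C. By Markov's inequality,
$$\Pr\big(\mathcal E\text{ and }a_1,\dots,a_k\in\mathcal B\big)\le\beta^k.$$

In particular, $\Pr(\mathcal E\text{ and }0\in\mathcal B)\le\beta$. Lemma 7 has three numerical hypotheses: one on the size of $\mathcal B$, one on triples, and one on quadruples. For each, Markov's inequality bounds by $1/4$ the probability that $\mathcal E$ holds and the hypothesis fails. So Lemma 7 applies with probability at least $1/4-o(1)$.

Fix such an outcome, and let $U$ be the subspace given by Lemma 7. The codewords with label in $U$ form a linear code with no bad words. Its size is at least
$$2^{k_0}\frac{D}{160\beta}=\frac{ND}{160\,C}\cdot\frac{2^n}{V}.\qquad∎$$

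## 6. Proof of Theorem 1

Choose $\varepsilon$ with $\varepsilon<\delta_0<1/2-\varepsilon$, and take $\eta$ from Proposition 8. Set $\ell=\lceil5/\eta\rceil$, $\mathcal O=\varnothing$ and $f=0$.

**The group.** Let $s\to\infty$. By the prime number theorem in arithmetic progressions, there are distinct primes $p_1,\dots,p_s\equiv1\pmod4$ in $[s^6,2s^6]$. Choose also a prime $p_0\in[2^{40s^2},2^{40s^2+1}]$. Let
$$A=\mathbb Z_{p_0}\times\mathbb Z_{p_1}\times\dots\times\mathbb Z_{p_s},\qquad P=\mathbb F_2^s.$$
For $1\le i\le s$, the $i$-th generator of $P$ acts by negating the factor $\mathbb Z_{p_i}$ and fixing the others. Put $n=\ell N$. Then $L=(40+o(1))s^2$ and $|A|=n^{1-o(1)}$.

Every $2$-subgroup of $G$ lies in a conjugate of $P$. Since $\mathbb Z_{p_0}$ is central, there are at most $p_1\cdots p_s=2^{o(s^2)}$ conjugates. Each has at most $2^{s^2}$ subgroups. This proves (H1).

**The algebra.** Let $e\in\mathbb F_2[A]$ be the idempotent corresponding to the set of faithful characters $A\to\overline{\mathbb F}_2^{\,\times}$. It is central in $R$. Put $R_*=eR$ and $R_0=(1-e)R$. Then $R^A\subseteq R_0$, and
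$$t_0/N\le\sum_{i=0}^s1/p_i\le2s^{-5}\le L^{-2}$$
for large $s$. This proves (H3). By faithfulness, no nonidentity element of $A$ fixes a nonzero element of $R_*$.

Let $\mathbb K$ be the extension of $\mathbb F_2$ generated by the $|A|$-th roots of unity. Then
$$[\mathbb K:\mathbb F_2]\le\operatorname{lcm}(p_0-1,\dots,p_s-1)\le4^{1-s}|A|.$$

The group $P$ acts freely on the faithful characters. Inducing such a character to $G$ gives a module of dimension $|P|$ over $\mathbb K$. It is absolutely simple, because its $A$-eigenlines have distinct characters and $P$ permutes them transitively. There is one isomorphism class for each $P$-orbit, and the squares of the dimensions sum to $\dim R_*$.

Thus $R_*\otimes\mathbb K$ is a product of copies of $\mathrm{Mat}_{|P|}(\mathbb K)$. By Wedderburn's theorems,
$$R_*=\bigoplus_iR_i,\qquad R_i\cong\mathrm{Mat}_{|P|}(\mathbb K_i),\qquad \mathbb K_i\subseteq\mathbb K.$$
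In particular, $\dim R_i\le4|A|=o(N)$.

The centre $\mathbb K_i$ of $R_i$ contains an element of multiplicative order $p_0$, so $|\mathbb K_i|>p_0$. We may therefore take $t_{\min}=|P|\log p_0$. This satisfies both limits in (H2).

Right submodules of $R_i^k$ correspond to $\mathbb K_i$-subspaces of $\mathbb K_i^{k|P|}$. A subspace of dimension $\tau$ gives a submodule of binary dimension $u_i=\tau|P|[\mathbb K_i:\mathbb F_2]$. Inside any given submodule of $R_i^k$, there are thus at most $|\mathbb K_i|^{k|P|\tau}\le2^{4u_i}$ submodules of dimension $u_i$. The same bound holds for codimension $u_i$.

A sequence $(u_i)$ with sum $t$ is specified by a list of at most $t/t_{\min}$ simple modules. So there are at most $N^{t/t_{\min}}\le2^t$ such sequences. The total number of submodules of dimension $t$, or of codimension $t$, is at most $2^{5t}\le2^{\eta\ell t}$. This proves (H2).

**The labels.** We use a classical family of quadratic forms of high rank; see [MS, Ch. 15]. Identify $P$ with the additive group of $\mathbb F_{2^s}$, and $R^A$ with the binary functions on $P$. Put $\nu=\lfloor s/4\rfloor$. Let $W$ consist of the words $(u,\dots,u)$ with
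$$u(z)=\operatorname{Tr}\Big(\sum_{i=1}^{\nu}a_iz^{2^i+1}\Big)+(\text{an }\mathbb F_2\text{-affine function of }z),\qquad a_i\in\mathbb F_{2^s}.$$

Suppose $(a_1,\dots,a_\nu)\neq0$. The radical of the bilinear form associated with $u$ is the set of roots of
$$\sum_{i=1}^\nu\Big(a_i^{2^\nu}z^{2^{\nu+i}}+(a_iz)^{2^{\nu-i}}\Big).$$
This is a nonzero polynomial of degree at most $2^{s/2}$. Squaring the character sum gives
$$\big|\mathbb E_z(-1)^{u(z)}\big|^2\le|\text{radical}|\,2^{-s}\le2^{-s/2}.$$
Nonzero affine functions have relative weight at least $1/2$. So every nonzero word of $W$ has weight at least $(1/2-o(1))n$. The estimate also shows that $u$ determines $(a_1,\dots,a_\nu)$.

Translating $z$ changes $u$ by an affine function. Therefore $W$ is $G$-invariant, and $\lambda=(a_1,\dots,a_\nu)$ is constant on orbits. We have
$$D=s\nu=\Theta(L),\qquad \dim W=D+s+1\le L/20.$$

**The rate and distance.** Each $R_i$ has dimension $o(N)$, and $t_0=o(N)$. So we can choose
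$$b_i\in\{\lfloor h(\delta_0)\ell\rfloor,\ \lfloor h(\delta_0)\ell\rfloor+1\}$$
with $r=(h(\delta_0)+o(1))n$. Then $k_0=(1-h(\delta_0)+o(1))n$.

Let $d$ be the largest integer for which $\mu/N\le2^{-D/3}$. Then $d/n\to\delta_0$. Since $V(n,d+1)/V(n,d)=O(1)$, condition (H6) holds for large $s$. Conditions (H4) and (H5) now follow from the facts above.

Proposition 8 gives a gain of $cND=cnD/\ell=\Omega(n\log n)$. ∎

## 7. Proof of Theorem 2

It suffices to treat an arbitrary sequence $d=d(n)$ in the stated range. Take $\eta$ from Proposition 8.

**The group.** Let $s$ be the largest integer with $s^74^s\le L$. Then $s^74^s=\Theta(L)$ and $s=\Theta(\log L)$. Let $a$ be the largest integer with $3^as^64^s\le n$. Put
$$A=\mathbb Z_{3^a},\qquad P=\mathbb F_2^s,\qquad G=A\times P,\qquad \ell=\lfloor n/N\rfloor.$$
Then $\ell=\Theta(s^62^s)$, so $\ell|P|=\Theta(L/s)$.

**The algebra.** Since $2$ is a primitive root modulo every power of $3$,
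$$R=\mathbb F_2[P]\oplus\bigoplus_{i=1}^a\mathbb K_i[P],\qquad [\mathbb K_i:\mathbb F_2]=2\cdot3^{i-1}.$$
Here the field $\mathbb K_i$ corresponds to the characters of $A$ of order $3^i$. Prime-power decompositions of this kind were used by Kasami [Ka] and in [GZ].

Let $a_0$ be the least integer with $3^{a_0}\ge s^22^s$. Put $R_i=\mathbb K_i[P]$ for $a_0<i\le a$, and let $R_0$ be the sum of the other summands. Then
$$t_0=3^{a_0}2^s=\Theta(L/s^5).$$
We may take $t_{\min}=2\cdot3^{a_0}$. This gives $t_{\min}/|P|\ge s^2$ and $\ell t_{\min}=\Omega(sL)$.

A submodule of $R_*^k$ is a direct sum of $\mathbb K_i$-subspaces of the spaces $\mathbb K_i^{k|P|}$. Fix the dimensions of these subspaces, or their codimensions in a given submodule, with binary total $t$. There are then at most $2^{4|P|t}$ choices.

The field degrees are distinct, so the possible dimension sequences correspond to distinct partitions of $t$. There are at most $2^t$ of them. Since $\ell/|P|\to\infty$, (H2) follows.

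**The remaining coordinates.** Let $a_1$ be the least integer with $3^{a_1}\ge s^23^{a_0}$. Expansion in base $3$ gives
$$n-\ell N=f+\sum_{a_1\le i<a}e_i\,3^i2^s,\qquad e_i\in\{0,1,2\},\qquad 0\le f<3^{a_1}2^s=O(L/s^3).$$
Let $\mathcal O$ contain $e_i$ copies of $\mathbb Z_{3^i}\times P$. Each $O\in\mathcal O$ has $|O|\ge s^2t_0$. Also $N=n^{1-o(1)}$, $\ell\to\infty$, and $G$ has at most $2^{s^2}=n^{o(1)}$ subgroups of $2$-power order. Conditions (H1) and (H3) follow.

**The labels.** Put $\alpha_1=1/2-\varepsilon/2$ and $b=\lceil\ell(1+h(\alpha_1))/2\rceil$. Let $W'$ be the left kernel of a uniformly random matrix in $\mathbb F_2[P]^{\ell\times b}$.

The algebra $\mathbb F_2[P]$ has at most $2^{|P|j}$ ideals of dimension $j$. By Lemma 4(a) and the argument for (7), the expected number of nonzero words of $W'$ with relative weight at most $\alpha_1$ is at most
$$\sum_{j\ge1}2^{(|P|+h(\alpha_1)\ell-b)j}=o(1).$$
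Fix a $W'$ with no such words. It has dimension at least $(\ell-b)|P|=\Omega(L/s)$. Regard it as a subspace of $(R^A)^\ell$ by repeating each coordinate $|A|$ times. Its nonzero words then have weight greater than $\alpha_1\ell N\ge d$.

The augmentation ideal $\mathfrak a$ of
$$\mathbb F_2[P]\cong\mathbb F_2[y_1,\dots,y_s]/(y_1^2,\dots,y_s^2)$$
satisfies $\mathfrak a^{s+1}=0$. So some quotient $\mathfrak a^iW'/\mathfrak a^{i+1}W'$ has dimension at least $\dim W'/(s+1)=\Omega(L/s^2)$. The group $G$ acts trivially on this quotient.

Put $W=\mathfrak a^iW'$. Identify the quotient with $\mathbb F_2^D\oplus\mathbb F_2^f$, and let $(\lambda,\varphi)$ be the quotient map. Since $f=O(L/s^3)$, we get
$$D=\Omega(L/s^2).$$
Also $\dim W\le\ell|P|=o(L)$. This proves (H5).

**The rates.** Condition (H6) says exactly that $|r-r^*|\le D/12$, where
$$r^*=\ell(N-t_0)+\dim W-n+\log(V/N)-\tfrac7{12}D=(h(\delta)+o(1))\ell N.$$

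Start with $b_i=\lceil(h(\delta)+4\eta)\ell\rceil$ for $a_0<i<a$. Let $b_a$ be the largest integer for which $r\le r^*$. The summand $R_a$ has dimension $2N/3$, and the other summands of $R_*$ have total dimension $N/3-t_0$. Hence
$$b_a=(h(\delta)-2\eta+o(1))\ell.$$

At this point $0\le r^*-r<\dim R_a$. Consecutive summands have dimension ratio $3$. By increasing each $b_i$ with $i<a$ by at most $2$, we can therefore arrange
$$0\le r^*-r<\dim R_{a_0+1}=2t_0=o(D).$$
This proves (H6). No nonidentity element of $A$ fixes a nonzero element of $R_a$, so (H4) holds as well.

Proposition 8 gives a gain of
$$cND=\Omega\Big(\frac{nL}{\ell s^2}\Big)=\Omega\Big(\frac{n2^s}{s}\Big)=\Omega\Big(\frac{n\sqrt{\log n}}{(\log\log n)^{9/2}}\Big).$$
For large $n$ this exceeds the stated factor. ∎
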